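\documentclass[a4paper,10pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=2cm]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\cV{\mathcal{V}}
\def\cP{\mathcal{P}}
\def\fs{\mathfrak{s}}
\def\fc{\mathfrak{c}}
\def\fx{\mathfrak{x}}
\def\be{\mathbf{e}}
\def\eps{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\title{Optimal growth of Sobolev norms for the Schrödinger equation on the torus with a real decaying potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given any subpolynomial function $f$, we construct on the torus of any dimension a real smooth potential, decaying like $t^{-1+o(1)}$ with all its derivatives, for which the $H^s$ norms of every nonzero solution of the Schrödinger equation grow faster than $f(t)$. Hence Bourgain's $t^\eps$ bound is optimal, even for decaying potentials. More generally, if the potential decays like $g(t)$, the rates which can be exceeded are exactly those that are subpolynomial in $\int_0^t g$. For potentials which are Gevrey of order $\sigma$ in space and $\tau\geq2\sigma$ in time, the optimal growth on $\T^d$ is $(\log\int_0^tg)^{(\tau+(d-1)\sigma)s}$. The lower bounds come from resonant pulses which permute the Fourier modes, and the upper bounds from a sharp estimate on chains of resonant frequencies.
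\end{abstract}

\section{Introduction}

\subsection{Main results}

We study how fast Sobolev norms can grow for the equation
\begin{equation}\label{main}
 i\partial_tu=-\Delta u+V(t,x)u,\qquad x\in\T^d:=\R^d/(2\pi\Z)^d,\quad d\geq1,
\end{equation}
when $V$ is real, smooth, and decays in time. Chabert \cite{Cha} found on $\T^2$ a potential tending to zero with all its derivatives, more slowly than any power of $t$, and one solution with $\|u(t)\|_{H^s}\geq c_{\delta,s}(\log t)^{s(1-\delta)}$ for all $\delta,s>0$. We obtain the optimal form of this statement.

Call \emph{profile} a nonincreasing function $g:\R\to(0,1]$ with $\int_0^\infty g=\infty$, and set
\[
 G(t):=2+\int_0^tg .
\]
Let $\cV^\infty(g)$ be the set of real $V\in\mathcal C^\infty(\R\times\T^d)$ such that
\begin{equation}\label{class}
 |\partial_t^k\partial_x^\alpha V(t,x)|\leq C_{k,\alpha}\,g(t)\qquad\text{for all }k,\alpha,t,x.
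\end{equation}
Integrable $g$ are left out because Gronwall's lemma then keeps all Sobolev norms bounded. A \emph{solution} of \eqref{main} has data in $L^2$. Its $L^2$ norm is conserved, and it is smooth if its data are.

\begin{theorem}\label{smooth}
Let $d\geq1$ and let $g$ be a profile.

(a) Let $f:[0,\infty)\to[1,\infty)$ satisfy $\log f(t)=o(\log G(t))$ as $t\to\infty$. There exists $V\in\cV^\infty(g)$ such that, for every nonzero solution of \eqref{main} and every $s>0$,
\begin{equation}\label{beat}
 \lim_{t\to+\infty}\frac{\|u(t)\|_{H^s}}{f(t)}=+\infty .
\end{equation}

(b) The condition on $f$ is necessary. For every $V\in\cV^\infty(g)$ and $s,\eps>0$ there is $C$ such that all solutions satisfy
\[
 \|u(t)\|_{H^s}\leq C\|u(0)\|_{H^s}+C\,G(t)^\eps\|u(0)\|_{L^2},\qquad t\geq0 .
\]
\end{theorem}

\begin{corollary}\label{cor}
Let $f\geq1$ satisfy $\log f(t)=o(\log t)$. There is a real smooth $V$, with $\|\partial_t^kV(t)\|_{H^m}=O(t^{-1+\eps})$ for all $k,m$ and $\eps>0$, such that \eqref{beat} holds for every nonzero solution and every $s>0$.
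\end{corollary}

The decay in the corollary cannot be improved to $O(1/t)$, since by (b) the growth would then be at most $(\log t)^{o(1)}$.

The second theorem concerns more regular potentials. Let $\cV^{\tau,\sigma}(g)$ be the Gevrey class defined by \eqref{class} with $C_{k,\alpha}=C^{1+k+|\alpha|}(k!)^\tau(|\alpha|!)^\sigma$ for some $C$.

\begin{theorem}\label{gevrey}
Let $d\geq1$, let $g$ be a profile, let $1\leq\sigma\leq\tau$, and set $\gamma:=\tau+(d-1)\sigma$.

(a) If $\tau=1$, assume that $\inf_tg(t+1)/g(t)>0$. There exists $V\in\cV^{\tau,\sigma}(g)$ such that, for every nonzero solution and every $s>0$,
\[
 \liminf_{t\to+\infty}\ (\log G(t))^{-\gamma s}\|u(t)\|_{H^s}>0 .
\]

(b) Assume that $\tau\geq2\sigma$ or $d=1$. For every $V\in\cV^{\tau,\sigma}(g)$ and $s>0$ there is $C$ such that all solutions satisfy
\begin{equation}\label{upper}
 \|u(t)\|_{H^s}\leq C\|u(0)\|_{H^s}+C(\log G(t))^{\gamma s}\|u(0)\|_{L^2},\qquad t\geq0 .
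\end{equation}

(c) In the other cases, \eqref{upper} holds with $(d+1)\sigma$ in place of $\gamma$. If $d=2$ and $\tau=\sigma$, it holds with any number larger than $7\sigma/3$.
\end{theorem}

The potential of \cite{Cha} has regularity $(\tau,\sigma)=(2,1)$ if its cutoff function is chosen Gevrey of order $2$. In that class, with $g(t)=t^{-a}$ for large $t$ and $0\leq a<1$, the optimal growth on $\T^2$ is therefore exactly $(\log t)^{3s}$. For analytic potentials on $\T^d$ we obtain the growth $(\log t)^{ds}$.

We do not determine the optimal exponent when $d\geq2$ and $\tau<2\sigma$. For analytic potentials on $\T^2$, the theorem places it between $2$ and $7/3$.

\subsection{Earlier work}

Bourgain \cite{Bo2} proved the bound $t^\eps$ for potentials with bounded derivatives, which corresponds to $g=1$ in Theorem \ref{smooth}(b). Other proofs and extensions are in \cite{De,BM,BLM}. He obtained logarithmic bounds for quasiperiodic analytic potentials in \cite{Bo1}, along with a time-periodic example of logarithmic growth on the circle.

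For general analytic or Gevrey potentials, bounds by a power of $\log t$ are due to Wang \cite{Wa} on the circle and to Fang and Zhang \cite{FZ} on $\T^d$, without matching examples. Maspero and Robert \cite{MR} obtained the sharp bound $(\log t)^s$ for analytic potentials on the circle, which corresponds to $d=\tau=1$, $g=1$ in Theorem \ref{gevrey}(b). Wu and Xue \cite{WX} recently proved upper bounds in Denjoy--Carleman classes.

Growth caused by a decaying potential was exhibited by Faou and Raphaël \cite{FR} for the harmonic oscillator on $\R^2$. For the oscillator on $\R$, Liang and Zhao \cite{LZ} obtain prescribed rates for all nonzero solutions, using perturbations $\phi(t)x^2$ with $\phi\to0$. On the torus, the closest work is \cite{Cha}, which was inspired by \cite{CKSTT}. We know of no stronger lower bound for smooth decaying potentials there.

From \cite{Cha} we keep the plan of switching on one Fourier mode of $V$ at a time, solving the resonant system exactly, and removing the other terms by integration by parts. Exchanging two levels by a weak resonant pulse is standard in quantum control. Our upper bounds follow the space-time point of view of \cite{Bo2,Wa}, with weights of Combes--Thomas type. Lemma \ref{barrier}(i) is a quantitative form of the cluster lemma of \cite{Bo2}, and its use of covolumes is borrowed from Pöschel's proof of Nekhoroshev's theorem \cite{Po}.

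\subsection{Idea of the proof}

In \cite{Cha}, the mode $e^{il\cdot x}$ of the potential oscillates at the time frequency $|l|^2$. In Section 2 we leave the time frequency free. A pulse then acts on the resonant system as an involution of $\Z^d$. Commutators of these involutions produce $3$-cycles, with which we shift larger and larger boxes of frequencies, so that every point of $\Z^d$ is sent to infinity.

In Section 3 we turn this sequence of involutions into a potential. In Section 4 we show that the errors are summable in operator norm on $L^2$. This is enough for lower bounds in $H^s$, and it treats all solutions at once.

In Section 5 we show that chains of almost resonant frequencies cannot cross large annuli. In Section 6 we deduce that the flux of mass through such an annulus is a very small multiple of an average of $g$, which gives the upper bounds.

\section{Fourier decomposition and resonant moves}

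\subsection{The resonant system of a pulse}

Write $u=\sum_na_n(t)e^{i(n\cdot x-|n|^2t)}$, and let $(\delta_n)$ be the canonical basis of $\ell^2(\Z^d)$. A \emph{pulse} is a potential $2b(t)\cos(l\cdot x-\omega t)$ with $b$ real, $l\in\Z^d\setminus\{0\}$ and $\omega\in\Z$. For a pulse, \eqref{main} reads
\begin{equation}\label{FS}
 i\partial_ta=b(t)\big(S(t)+S(t)^*\big)a,\qquad S(t)\delta_n=e^{i\theta_nt}\delta_{n+l},\qquad\theta_n:=|n+l|^2-|n|^2-\omega\in\Z .
\end{equation}
Keeping in $S$ only the terms with $\theta_n=0$ gives the \emph{resonant system}
\begin{equation}\label{RFS}
 i\partial_ta=b(t)Aa .
\end{equation}

Since $\theta_{n+l}=\theta_n+2|l|^2$, the pairs $\{n,n+l\}$ with $\theta_n=0$ are disjoint. Let $\fs=\fs_{l,\omega}$ be the involution of $\Z^d$ which exchanges the two points of each such pair and fixes all other points. We call it a \emph{move}. We have $A\delta_n=0$ if $\fs n=n$. Otherwise $A\delta_n=\delta_{\fs n}$, and
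\begin{equation}\label{rabi}
 e^{-iyA}\delta_n=\cos(y)\,\delta_n-i\sin(y)\,\delta_{\fs n}.
\end{equation}
So if $\int b=\pi/2$, the resonant system permutes the modes according to $\fs$, up to phases.

\subsection{A family of moves sending every frequency to infinity}

We call \emph{height} of a lattice point its last coordinate.

\begin{lemma}\label{stages}
Let $1\leq\sigma\leq\tau$ and $\gamma=\tau+(d-1)\sigma$. There are a constant $C$ and, for each $j\geq1$, a list of $N_j$ moves $\fs_{l,\omega}$, called stage $j$, such that
\[
 1\leq N_j\leq Cj^C,\qquad|l|\leq Cj^{\sigma/\gamma},\qquad|\omega|\leq Cj^{\tau/\gamma},
\]
with the following property. If the stages are performed in order, then for each $n\in\Z^d$ there is $C_n$ such that, for all $j$, the image of $n$ has height at least $j-C_n$ throughout stage $j$.
\end{lemma}

The proof rests on another lemma. Fix an even integer $K\geq4$ and an integer $R_1\geq6K$, and set
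\[
 R_r:=(K/2)^{r-1}R_1,\qquad B_r:=\prod_{k=1}^r\{1-R_k,\dots,R_k\}\subset\Z^r,
\]
where $B_0$ is a single point. Let $(\be_r)$ be the canonical basis of $\Z^d$. The moves of \emph{level} $1$ are those with $l=\be_1$ and $|\omega|\leq2R_1$. The moves of level $r\in\{2,\dots,d\}$ are those with $l=\be_r-K\be_{r-1}$ and $|\omega|\leq K$. A move of level at most $r$ acts on $\Z^r\times\Z^{d-r}$ through a permutation of the first factor only.

\begin{lemma}\label{layers}
For $|h|<R_d$, let $\fx_h$ exchange $(m,h)$ and $(m,h+1)$ for all $m\in B_{d-1}$, and fix the rest of $\Z^d$. Then $\fx_h$ is a product of at most $R_d^{C(d)}$ moves of levels $1,\dots,d$, such that no partial product changes the height of any point by more than $5$.
\end{lemma}

\begin{proof}
The move $\fs_{\be_1,2h+1}$ acts on $\Z$ as the transposition $(h\ \,h+1)$. This settles the case $d=1$. It also proves the case $r=1$ of the following assertion.

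\smallskip
$(P_r)$ \emph{Every even permutation of $B_r$, extended by the identity to $\Z^r$, is a product of at most $R_d^{C(r)}$ moves of level at most $r$.}
\smallskip

Assume $(P_r)$ for some $r<d$. We work in $\Z^{r+1}=\Z^r\times\Z$, where the permutations given by $(P_r)$ permute the columns $\{m\}\times\Z$ and preserve heights. For $v\in\Z$, ``column $v$'' means $\{v\be_r\}\times\Z$.

\emph{Step 1: one $3$-cycle.} Let $|h|<R_{r+1}$. Choose $v\in\Z$ such that $\omega:=2h+1+K^2-2Kv$ satisfies $|\omega|\leq K$. Then $|v|\leq(R_r+K+1)/2$. As $R_r\geq6K$, the columns $v-K-2,\dots,v+2$ all lie over $B_r$. Let $\fs$ be the move of level $r+1$ with this $\omega$. For this move,
\[
 \theta_{(m,h')}=2(h'-h)-2K(m_r-v).
\]
Thus $\fs$ changes the column by $0$ or $\pm K$. The only point of column $v$ which it sends to column $v-K$ is $(v\be_r,h)$, whose image is $y:=((v-K)\be_r,h+1)$. Moreover $\fs$ fixes $z:=((v+1)\be_r,h)$, because $\theta_z$ and $\theta_{z-l}$ are both negative.

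Let $\pi$ be the $3$-cycle of columns $v\to v+1\to v+2\to v$, and let $\pi'$ be a $3$-cycle of the columns $v-K$, $v-K-1$, $v-K-2$. Set $\fc:=\fs\pi\fs\pi^{-1}$. The support of $\fc$ is contained in the union of the support of $\pi$ and of its image by $\fs$. It can therefore meet the support of $\pi'$ only at $y$, and
\[
 \fc(y)=\fs\pi(v\be_r,h)=\fs(z)=z .
\]
Hence $\fc$ agrees with the transposition $(y\ z)$ on the support of $\pi'$, so that
\[
 \fc\pi'\fc^{-1}\pi'^{-1}=(y\ z)\,\pi'\,(y\ z)\,\pi'^{-1}=(y\ z)(\pi'y\ \,z).
\]
This is a $3$-cycle. Its points lie in three distinct columns, at heights $h+1$, $h+1$ and $h$.

The alternating group of $B_r$ is $3$-transitive. By conjugation and inversion we thus obtain every $3$-cycle with support $\{(m,h+1),(m',h+1),(m'',h)\}$, where $m,m',m''\in B_r$ are distinct. Call these cycles \emph{elementary}. Each is a product of four moves of level $r+1$ and at most eight permutations given by $(P_r)$.

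\emph{Step 2: all even permutations.} Let $X=B_r\times I$, where $I\subset\{1-R_{r+1},\dots,R_{r+1}\}$ is an interval with at least two elements. The supports of the elementary cycles contained in $X$ form a connected hypergraph covering $X$. It is classical that such a family of $3$-cycles generates the alternating group of $X$: indeed, the alternating group of a set with at least three points, together with a $3$-cycle meeting that set, generates the alternating group of the union.

This group is transitive on ordered triples of distinct points, and there are fewer than $|X|^3$ triples. So any triple is sent to any other by a product of at most $|X|^3$ elementary cycles. By conjugation, any $3$-cycle of $X$ is a product of at most $2|X|^3+1$ elementary cycles, and any even permutation is a product of at most $3|X|^4$. Taking $X=B_{r+1}$ proves $(P_{r+1})$.

Finally take $r=d-1$ and $I=\{h,h+1\}$. The permutation $\fx_h$ of $X$ is even because $|B_{d-1}|$ is even, so Step 2 applies to it. A product of elementary cycles of $X$ changes heights by at most $1$. While one more cycle is being performed, only its four moves of level $d$ change heights, each by at most $1$.
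\end{proof}

\begin{proof}[Proof of Lemma \ref{stages}]
At stage $j$, take $K=2\lceil j^{\sigma/\gamma}\rceil+2$ and $R_1=6K+\lceil j^{\tau/\gamma}\rceil$. Since $\sigma\leq\tau$, we have $R_1\leq Cj^{\tau/\gamma}$ and $j\leq R_d\leq Cj$. The stage consists of $\fx_{j-1},\fx_{j-2},\dots,\fx_{1-j}$, in this order, each written as in Lemma \ref{layers}. The bounds on $N_j$, $l$ and $\omega$ follow.

Set $D_j:=B_{d-1}\times\{1-j,\dots,j\}$, with the box $B_{d-1}$ of stage $j$. These sets increase to $\Z^d$. Stage $j$ permutes $D_j$ and fixes its complement. It raises by one unit every point of $D_j$ of height less than $j$, and in particular every point of $D_{j-1}$.

Let $n\in D_{j_0}$. After stage $j_0$ its image is still in $D_{j_0}$. In each later stage, one of the $\fx_h$ raises it by one unit and the others fix it. By Lemma \ref{layers}, its height throughout stage $j>j_0$ is at least $j-2j_0-5$.
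\end{proof}

\section{The potential and the resonant solution}

For Theorem \ref{gevrey}(a) we use Lemma \ref{stages} with the given $\sigma,\tau$. For Theorem \ref{smooth}(a) we use it with $\sigma=1$, $\tau=2$.

\subsection{Solution to the resonant system}

Number the moves consecutively as $\fs_{l_p,\omega_p}$, $p\geq1$, and let $j(p)$ be the stage of the $p$-th move. Let $\beta_j\in(0,1]$ be a nonincreasing sequence which decays faster than any power of $j$. We fix it below. Since $\int_0^\infty g=\infty$ and $g\leq1$, we can divide $[0,\infty)$ into consecutive bounded intervals $I_p$ such that
\[
 b_p:=\beta_{j(p)}\,g\,\mathbf 1_{I_p}\qquad\text{satisfies}\qquad\int b_p=\frac\pi2 .
\]
Set $V_0:=\sum_p2b_p(t)\cos(l_p\cdot x-\omega_pt)$, and $J(t):=j(p)$ for $t\in I_p$. Adding the integrals of $g$ over the intervals $I_p$ gives
\begin{equation}\label{clock}
 J(t)\leq G(t)\leq CJ(t)^C\beta_{J(t)}^{-1}.
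\end{equation}

Let $Y_{\rm res}(t,t')$ be the unitary propagator obtained by solving \eqref{RFS} on each $I_p$. Let $\Pi_t$ be the projection on the modes of height at most $J(t)/2$. By \eqref{rabi} and Lemma \ref{stages}, for each $n$ we have $\Pi_tY_{\rm res}(t,0)\delta_n=0$ when $t$ is large. By density,
\begin{equation}\label{escape}
 \lim_{t\to\infty}\|\Pi_tY_{\rm res}(t,0)a\|_{\ell^2}=0\qquad\text{for every }a\in\ell^2(\Z^d).
\end{equation}

\subsection{Smoothing the potential}

Choose $\kappa\geq0$, with integral $1$ and finite first moment, such that
\[
 g*|\kappa^{(k)}|\leq C^{k+1}(k!)^\tau g\qquad\text{for all }k.
\]
If $\tau>1$, a Gevrey bump function of order $\tau$ supported in $[-1,0]$ works, because $g$ is nonincreasing. If $\tau=1$, a Gaussian works, by Cauchy's estimates and the inequality $g(t-y)\leq Ce^{C|y|}g(t)$, which follows from the extra assumption on $g$. Our potential is
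\[
 V(t,x):=\sum_p2(b_p*\kappa)(t)\cos(l_p\cdot x-\omega_pt).
\]
The total variation of $b_p$ on $\R$ is at most $2\beta_{j(p)}$, so $\|b_p*\kappa-b_p\|_{L^1}\leq C\beta_{j(p)}$. Therefore
\begin{equation}\label{L1}
 \int_0^\infty\|V(t)-V_0(t)\|_{L^\infty}\,dt\leq C\sum_jN_j\beta_j<\infty .
\end{equation}
As the $I_p$ are disjoint, Leibniz's rule gives
\begin{equation}\label{leibniz}
 |\partial_t^k\partial_x^\alpha V|\leq C^{1+k+|\alpha|}\,g(t)\max_{k_1+k_2=k}\Big((k_1!)^\tau\sup_j\beta_j\,j^{(\tau k_2+\sigma|\alpha|)/\gamma}\Big).
\end{equation}
In particular $V\in\cV^\infty(g)$.

\subsection{Choice of the amplitudes}

For Theorem \ref{smooth}(a), set
\[
 \eta_j:=\min\Big(1,\ \frac1j+\sup_{t\geq0,\ G(t)\geq j}\frac{\log f(t)}{\log G(t)}\Big),\qquad\beta_j:=j^{-1/\sqrt{\eta_j}} .
\]
The sequence $\eta_j$ is nonincreasing and tends to $0$, so $(\beta_j)$ is admissible. By \eqref{clock}, for large $t$ and $J=J(t)$,
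\begin{equation}\label{rate1}
 \log f(t)\leq\eta_J\log G(t)\leq(C\eta_J+\sqrt{\eta_J})\log J=o(\log J).
\end{equation}

For Theorem \ref{gevrey}(a), set $\beta_j:=\exp(-j^{1/\gamma})$. For $L>0$ we have $L^{\tau k}\leq(2\tau)^{\tau k}(k!)^\tau e^{L/2}$, and likewise with $\sigma$. Taking $L=j^{1/\gamma}$ in \eqref{leibniz} shows that $V\in\cV^{\tau,\sigma}(g)$. By \eqref{clock},
\begin{equation}\label{rate2}
 J(t)\geq c\,(\log G(t))^\gamma .
\end{equation}

\section{Approximation and lower bounds}

Let $Y$ and $Y_0$ be the unitary propagators of \eqref{main} with potentials $V$ and $V_0$, written in the variables $(a_n)$. In this section $\|\cdot\|$ is the operator norm on $\ell^2$.

\subsection{The error during one pulse}

\begin{lemma}\label{pulse}
If $t'\leq t$ belong to $\overline{I_p}$, then $\|Y_0(t,t')-Y_{\rm res}(t,t')\|\leq14\beta_{j(p)}$.
\end{lemma}

\begin{proof}
Write $b=b_p$ and $\beta=\beta_{j(p)}$. Define $Z_1(t)\delta_n=(i\theta_n)^{-1}e^{i\theta_nt}\delta_{n+l}$ if $\theta_n\neq0$, and $Z_1(t)\delta_n=0$ otherwise. The $\theta_n$ are integers, so $Z:=Z_1+Z_1^*$ has norm at most $2$. Its strong derivative is $Z'=S+S^*-A$. With all propagators starting at $t'$, \eqref{FS} and \eqref{RFS} give
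\[
 Y_{\rm res}^*Y_0(t)-\mathrm{Id}=-i\int_{t'}^tb\,Y_{\rm res}^*Z'Y_0,\qquad\big\|Y_{\rm res}^*Z'Y_0-(Y_{\rm res}^*ZY_0)'\big\|\leq6b .
\]
On $I_p$ the function $b$ is nonincreasing and $0\leq b\leq\beta$. Integration by parts therefore bounds $\int b\,(Y_{\rm res}^*ZY_0)'$ in norm by $4\beta$. The remainder is at most $6\int b^2\leq3\pi\beta$.
\end{proof}

\subsection{Cauchy criterion and growth of all solutions}

By Lemma \ref{pulse}, unitarity and Duhamel's formula, for $0\leq t'\leq t$,
\[
 \|Y(t,t')-Y_{\rm res}(t,t')\|\leq\int_{t'}^\infty\|V-V_0\|_{L^\infty}+14\sum_{j\geq J(t')}N_j\beta_j .
\]
By \eqref{L1}, the right-hand side tends to $0$ as $t'\to\infty$. Hence, for any solution $a(t)=Y(t,0)a(0)$, the family $Y_{\rm res}(t,0)^*a(t)$ is Cauchy in $\ell^2$ as $t\to\infty$. Its limit $a^\infty$ satisfies $\|a(t)-Y_{\rm res}(t,0)a^\infty\|_{\ell^2}\to0$.

Now \eqref{escape} gives $\Pi_ta(t)\to0$. Asymptotically all the mass thus lies at frequencies $|n|>J(t)/2$, and
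\[
 \|u(t)\|_{H^s}\geq(1-o(1))\,(J(t)/2)^s\,\|u(0)\|_{L^2}.
\]
With \eqref{rate1} and \eqref{rate2}, this proves part (a) of both theorems.

To prove Corollary \ref{cor}, choose a nonincreasing $\eta:[1,\infty)\to(0,1]$ tending to $0$ so slowly that $1+\log f(t)=o(\eta(t)\log t)$. Set $g(t)=t^{-1+\eta(t)}$ for $t\geq1$ and $g(t)=1$ for $t<1$. Then $g$ is nonincreasing and $G(t)\geq tg(t)=t^{\eta(t)}\to\infty$. So $g$ is a profile and Theorem \ref{smooth}(a) applies.

\section{Chains of almost resonant frequencies}

Let $1\leq K\leq\Omega$. A \emph{$(K,\Omega)$-chain} is a finite sequence in $\Z^d$ in which any two neighbours $n$ and $n+l$ satisfy
\begin{equation}\label{step}
 0<|l|\leq K,\qquad\big|2n\cdot l+|l|^2\big|=\big||n+l|^2-|n|^2\big|\leq\Omega .
\end{equation}
A number $\lambda\geq4K$ is a \emph{$(K,\Omega)$-barrier} if no such chain joins $\{|n|\leq\lambda\}$ to $\{|n|>2\lambda\}$.

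\begin{lemma}\label{barrier}
The number $\lambda$ is a $(K,\Omega)$-barrier in each of the following cases:

(i) $\lambda\geq2^{d+1}K^{d-1}\max(\Omega,K^2)$;

(ii) $d=1$ and $\lambda\geq4\Omega$;

(iii) $d=2$, $\Omega=K$ and $\lambda\geq C_\eps K^{7/3+\eps}$, where $\eps>0$ and $C_\eps$ is large enough.
\end{lemma}

\subsection{Proof of (i) and (ii)}

If $d=1$, two neighbours $n,m$ with $|n|\neq|m|$ satisfy $|n|+|m|\leq\Omega$. This gives (ii).

For (i) we may assume $\Omega\geq K^2$. Then $|n\cdot l|\leq\Omega$ at both ends $n$ of any step $l$. Suppose that the steps of a chain span a subspace $E$ of dimension $r$. Let $\pi_E$ be the orthogonal projection on $E$, and let $\vol E$ be the covolume of $E\cap\Z^d$ in $E$, with $\vol\{0\}=1$. Then $1\leq\vol E\leq K^r$. We claim that every point $n$ of the chain satisfies
\begin{equation}\label{covol}
 \vol E\cdot|\pi_En|\leq(2^r-1)\,\Omega K^{r-1}.
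\end{equation}

This is trivial for $r=0$, and we argue by induction. Take a maximal subchain of consecutive points which contains $n$ and whose steps span a subspace $E'\neq E$. At one of its ends $n'$ there is a further step $l$, and $E=E'\oplus\R l$ by maximality. Let $\nu\in E$ be a unit normal to $E'$. We have
\[
 \nu\cdot n=\nu\cdot n',\qquad\vol E\leq|l\cdot\nu|\vol E'\leq K\vol E',\qquad|l\cdot\nu|\,|\nu\cdot n'|\leq\Omega+K|\pi_{E'}n'| .
\]
Since $|\pi_En|\leq|\pi_{E'}n|+|\nu\cdot n|$, the induction hypothesis gives
\[
 \vol E\cdot|\pi_En|\leq\vol E'\,\big(K|\pi_{E'}n|+K|\pi_{E'}n'|+\Omega\big)\leq\big(2(2^{r-1}-1)+1\big)\Omega K^{r-1}.
\]
This is \eqref{covol}. Differences of points of the chain lie in $E$, so the diameter of the chain is less than $2^{d+1}\Omega K^{d-1}\leq\lambda$. This proves (i).

\subsection{Proof of (iii)}

This case is used only for the last assertion of Theorem \ref{gevrey}(c). Suppose that $\lambda$ is not a barrier. We can then extract a chain of distinct points of $\{\lambda\leq|n|\leq2\lambda\}$ going from $|n|\leq5\lambda/4$ to $|n|\geq7\lambda/4$. It has at least $\lambda^2/K$ steps, and $|n\cdot l|\leq K^2$ at both ends of each step. We set $M:=K^{1/3}$ and use the planar inequality
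\begin{equation}\label{wedge}
 |n|\,|\det(l,q)|\leq|n\cdot l|\,|q|+|n\cdot q|\,|l| .
\end{equation}

\emph{The chain stays in a narrow sector.} Let $q\in\Z^2$ be primitive with $|q|\leq M$. At the ends of a step parallel to $q$, \eqref{step} gives $|n\cdot q|\leq KM$. At the ends of any other step, \eqref{wedge} gives $|n\cdot q|\geq\lambda/(2K)>KM$. So either all steps are parallel to $q$, or none is. In the first case the diameter would be at most $2KM<\lambda/2$, which is false. Hence $|n\cdot q|>KM\geq|l\cdot q|$ along the chain, and $n\cdot q$ has constant sign.

The lines $q^\perp$ with $|q|\leq M$ cut the plane into sectors of angle $O(1/M)$, and the chain lies in one of them. Each step makes an angle $O(K^2/\lambda)=O(1/M)$ with $n^\perp$. All steps therefore belong to a double sector $\Sigma$ of angle $O(1/M)$. For $r\geq1$, $\Sigma$ contains $O(r^2/M+r)$ lattice points of norm at most $r$, so
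\begin{equation}\label{sector}
 \sum_{l\in\Sigma\cap\Z^2,\ 0<|l|\leq r}|l|^{-1}\leq C(r/M+\log2r).
\end{equation}

\emph{The chain has many corners.} Write a step as $l=kq$ with $q$ primitive and $k\geq1$. Given $l$, \eqref{step} leaves $O(K/k)$ values for $n\cdot q$, and each corresponds to $O(\lambda/|q|)$ points $n$. By \eqref{sector}, the number of steps with $|q|^2\leq2K$ is $O(\lambda K^{7/6}\log2K)$. This is less than $\lambda^2/(2K)$.

If two consecutive steps are parallel to $q$, then some point $n$ has distinct neighbours $n+k'q$ and $n+k''q$, and \eqref{step} forces $|q|^2\leq2K$. Consequently at least $\lambda^2/(2K)-1$ points $n$ of the chain are \emph{corners}, meaning that their neighbours $n+l$, $n+l'$ satisfy $D:=\det(l,l')\neq0$.

\emph{There are few possible corners.} By \eqref{wedge}, $|D|\leq2K^3/\lambda\leq K$. Given $l$ and $l'$, the pair $(n\cdot l,n\cdot l')$ determines $n$. It lies in a square of side $K$, and in a sublattice of $\Z^2$ of index $|D|$ which contains $D\Z^2$. This leaves $O(K^2/|D|)$ choices for $n$.

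Given $l=kq$, the integer $D$ is a multiple of $k$, and each value of $D$ leaves $O(K/|q|)$ choices for $l'$. Summing over $D$, each $l$ occurs in $O(K^3|l|^{-1}\log2K)$ corners. By \eqref{sector} there are $O(K^{11/3}\log2K)$ corners in all. Thus $\lambda^2\leq CK^{14/3}\log2K$, a contradiction. \qed

\section{Upper bounds and conclusion}

Let $V$ belong to $\cV^\infty(g)$ (the smooth case) or to $\cV^{\tau,\sigma}(g)$ (the Gevrey case), and let $u$ be a solution with $\|u(0)\|_{L^2}=1$. From now on $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(\R\times\T^d)$, and $\langle t\rangle=(1+t^2)^{1/2}$.

\subsection{Space-time decomposition of the potential}

The frequency $(\omega,n)\in\R\times\Z^d$ corresponds to $e^{i(n\cdot x-\omega t)}$, and functions of $(\omega,n)$ are identified with Fourier multipliers. Distances between frequencies are measured with the subadditive function
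\[
 \rho(\omega,n):=\log(1+|\omega|+|n|)\quad\text{(smooth case)},\qquad\rho(\omega,n):=|\omega|^{1/\tau}+|n|^{1/\sigma}\quad\text{(Gevrey case)}.
\]
Set $\tilde g:=g*\langle\cdot\rangle^{-4}$. This function is bounded, and
\begin{equation}\label{gtilde}
 \tilde g(t)\leq4\langle t-T\rangle^4\tilde g(T),\qquad\int_0^T\tilde g\leq\int_\R\langle y\rangle^{-4}\big(|y|+G(T)\big)dy\leq CG(T)\quad(T\geq0).
\end{equation}

Take $\vartheta\in\mathcal C_c^\infty(-1,1)$ with $\sum_{k\in\Z}\vartheta(\omega-k)=1$. For $\zeta=(k,l)\in\Z\times\Z^d$, let $W_\zeta$ be the image of $V$ by the multiplier $\vartheta(\omega-k)\mathbf 1_{n=l}$. Then
\begin{equation}\label{pieces}
 V=\sum_\zeta W_\zeta,\qquad|W_\zeta(t,x)|\leq w_\zeta\,\tilde g(t),\qquad\sum_\zeta w_\zeta e^{\mu\rho(\zeta)}<\infty,
\end{equation}
for every $\mu>0$ in the smooth case, and for some $\mu>0$ in the Gevrey case.

Indeed, for $|k|\geq2$ the multiplier $\vartheta(\omega-k)\omega^{-m}$ has a kernel bounded by $C^{m+1}|k|^{-m}\langle t\rangle^{-4}$, and we apply it to the $l$-th Fourier coefficient of $(i\partial_t)^mV$. Alternatively, we may integrate by parts $m$ times in $x$. In the smooth case this shows that $w_\zeta$ can be taken rapidly decreasing. In the Gevrey case it gives
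\[
 w_\zeta\leq\inf_mC^{m+1}\min\big((m!)^\tau(1+|k|)^{-m},\ (m!)^\sigma(1+|l|)^{-m}\big)\leq Ce^{-c\rho(\zeta)} .
\]
We fix $\mu$ as in \eqref{pieces}. Constants may depend on $\mu$ and $V$.

\subsection{Concentration near the paraboloid}

Let $\cP:=\{(|n|^2,n):n\in\Z^d\}$, and let $Q_r$ be the projection on the frequencies at distance more than $r$ from $\cP$. Let $\Phi$ be the set of Schwartz functions $\phi(t)$ with spectrum in $[-1,1]$ and $\|\phi\|_{L^2}\leq1$. Note that $\phi\in\Phi$ implies $\phi'\in\Phi$.

\begin{lemma}\label{agmon}
For all $\phi\in\Phi$ and $r>0$, we have $\|Q_r(\phi u)\|\leq Ce^{-\mu r}$.
\end{lemma}

\begin{proof}
Set $\psi:=\mu\min(r,\dist(\cdot,\cP))$, which is bounded and $\mu$-Lipschitz. Split the frequency space into cells $[k,k+1)\times\{n\}$, $k\in\Z$. Multiplication by $W_\zeta$ sends each cell into its translate by $\zeta$ and the two cells adjacent to that translate in $\omega$. Between the initial cell and these three, $\psi$ varies by at most $\mu(\rho(\zeta)+2)$. By orthogonality of the cells, $e^\psi W_\zeta e^{-\psi}$ has operator norm at most $Cw_\zeta e^{\mu\rho(\zeta)}$. So $e^\psi Ve^{-\psi}$ has norm at most $C_1$, independently of $r$.

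Let $m:=\sup_{\phi\in\Phi}\|e^\psi(\phi u)\|$, which is finite. From \eqref{main},
\begin{equation}\label{local}
 (-i\partial_t-\Delta)(\phi u)=-i\phi'u-V\phi u .
\end{equation}
Hence $\|(|n|^2-\omega)e^\psi(\phi u)\|\leq(1+C_1)m$. The region $||n|^2-\omega|>2(1+C_1)$ thus contributes at most $m/2$ to $\|e^\psi(\phi u)\|$. On its complement, $e^\psi\leq C_2$ with $C_2$ independent of $r$. So $m\leq C_2+m/2$, that is $m\leq2C_2$. Since $\psi=\mu r$ on the support of $Q_r$, the lemma follows.
\end{proof}

\subsection{The flux through a barrier}

Fix $\phi\in\Phi$ with no zero in $[-1,1]$, and set $F_T(t,x):=\phi(t-T)u(t,x)$. Let $P_{>\lambda}$ be the projection on $|n|>\lambda$.

\begin{lemma}\label{flux}
Let $L\geq16$. Assume that $\rho(\omega,l)\leq L$ implies $|l|\leq K$ and $|\omega|\leq\Omega$, and that $\lambda$ is a $(K,\Omega)$-barrier. Then for $T\geq0$,
\[
 \|P_{>3\lambda}F_T\|^2\leq\|P_{>\lambda/2}F_0\|^2+CG(T)e^{-\mu L/8},
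\]
where $C$ is independent of $T,L,K,\Omega,\lambda$ and $u$.
\end{lemma}

\begin{proof}
Let $\cP_0$ be the part of $\cP$ lying over the points which belong to $\{|n|\leq\lambda\}$ or are joined to it by a chain, and let $\cP_1:=\cP\setminus\cP_0$. Then $\dist(\cP_0,\cP_1)\geq L$. Moreover $|n|\leq2\lambda$ on $\cP_0$ and $|n|>\lambda$ on $\cP_1$.

Let $\chi$ be the indicator function of $\{\dist(\cdot,\cP_1)<L/2\}$, convolved in $\omega$ with a fixed smooth probability density supported in $[-1,1]$. Then $0\leq\chi\leq1$. Within distance $3L/8$ of $\cP_1$ we have $\chi=1$, and within distance $3L/8$ of $\cP_0$ we have $\chi=0$. With $Q:=Q_{L/8}$, and because $\lambda\geq4K$,
\begin{equation}\label{sandwich}
 P_{>3\lambda}-Q\leq\chi\leq P_{>\lambda/2}.
\end{equation}

By \eqref{local}, $\partial_TF_T=-i(-i\partial_t-\Delta+V)F_T$. Since $\chi$ commutes with the self-adjoint operator $-i\partial_t-\Delta$,
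\begin{equation}\label{deriv}
 \Big|\frac d{dT}\langle\chi F_T,F_T\rangle\Big|=|\langle[V,\chi]F_T,F_T\rangle|\leq\sum_\zeta|\langle[W_\zeta,\chi]F_T,F_T\rangle| .
\end{equation}
The first four $\omega$-derivatives of $\chi$ are bounded by absolute constants. By Plancherel's theorem, it follows that $\|\langle t-T\rangle^4\chi F_T\|\leq C\|\langle t-T\rangle^4F_T\|\leq C$. With \eqref{gtilde} and \eqref{pieces}, this gives
\[
 \|[W_\zeta,\chi]^*F_T\|\leq w_\zeta\big(\|\tilde gF_T\|+\|\tilde g\,\chi F_T\|\big)\leq Cw_\zeta\,\tilde g(T).
\]
The terms of \eqref{deriv} with $\rho(\zeta)>L/8$ therefore add up to at most $C\tilde g(T)e^{-\mu L/8}$.

If $\rho(\zeta)\leq L/8$, multiplication by $W_\zeta$ displaces frequencies by at most $L/4$. Now $\chi$ is constant on every ball of radius $L/4$ whose centre is within $L/8$ of $\cP$. Hence $[W_\zeta,\chi](1-Q)=0$, and Lemma \ref{agmon} yields
\[
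 |\langle[W_\zeta,\chi]F_T,F_T\rangle|=|\langle QF_T,[W_\zeta,\chi]^*F_T\rangle|\leq Cw_\zeta\,\tilde g(T)e^{-\mu L/8}.
\]
So \eqref{deriv} is at most $C\tilde g(T)e^{-\mu L/8}$. We integrate in $T$ using \eqref{gtilde}, and conclude with \eqref{sandwich} and Lemma \ref{agmon}.
\end{proof}

\subsection{End of the proof}

Let $s>0$ and $u(0)\in H^s$. We have the elementary bound $\|u(t)\|_{H^s}\leq C\langle t-t'\rangle^s\|u(t')\|_{H^s}$. For integer $s$ it follows by induction from $|\frac d{dt}\|u\|_{H^s}|\leq C\|u\|_{H^{s-1}}$, and for other $s$ by interpolation. Consequently
\[
 \|u(T)\|_{H^s}\leq C\|F_T\|_{L^2_tH^s_x},\qquad\|F_0\|_{L^2_tH^s_x}\leq C\|u(0)\|_{H^s}.
\]
Suppose that Lemma \ref{flux} applies to every $\lambda\geq\lambda_0$, with some $L=L(\lambda)$. Let $\Lambda\geq\lambda_0$. Multiplying by $\lambda^{2s}$ and summing over $\lambda=\Lambda,2\Lambda,4\Lambda,\dots$, we obtain
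\begin{equation}\label{final}
 \|u(T)\|_{H^s}^2\leq C\|u(0)\|_{H^s}^2+C\Lambda^{2s}+CG(T)\sum_\lambda\lambda^{2s}e^{-\mu L(\lambda)/8}.
\end{equation}

In the smooth case, take $K=\Omega=e^L$. Lemma \ref{barrier}(i) allows $e^{L(\lambda)}=\frac12\lambda^{1/(d+1)}$ for large $\lambda$. Choose $\mu=8(d+1)(2s+s/\eps)$, so that the sum in \eqref{final} is $O(\Lambda^{-s/\eps})$. The choice $\Lambda=\lambda_0G(T)^{\eps/s}$ proves Theorem \ref{smooth}(b).

In the Gevrey case, take $K=L^\sigma$ and $\Omega=L^\tau$. Lemma \ref{barrier} allows $L(\lambda)=c\lambda^{1/\gamma'}$ for large $\lambda$, where
\begin{itemize}
\item $\gamma'=(d-1)\sigma+\max(\tau,2\sigma)$ in general, by (i);
\item $\gamma'=\tau$ if $d=1$, by (ii);
\item $\gamma'$ is any number larger than $7\sigma/3$ if $d=2$ and $\tau=\sigma$, by (iii).
\end{itemize}
The sum in \eqref{final} is then $O(\exp(-c'\Lambda^{1/\gamma'}))$. If $\Lambda=C'(\log G(T))^{\gamma'}$ with $C'$ large, the last term of \eqref{final} is bounded. This gives \eqref{upper} with exponent $\gamma'$, and proves parts (b) and (c) of Theorem \ref{gevrey}. \qed

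\end{document}
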